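\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{condition}{Condition}[section]
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\TA}{T_{\mathrm{Arn},\epsilon}}
\newcommand{\TP}{T_{\mathrm{P},\epsilon}}
\newcommand{\bxi}{\boldsymbol\xi}

\title[Universality and optimality of the Arnoldi method]{Universality and optimality of the Arnoldi method on non-Hermitian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We analyze the Arnoldi method on $N\times N$ matrices whose entries are iid and have a bounded density. The error for every eigenvalue, at every step, is determined up to a power of $N$. For complex entries and $\log N\ll\log\epsilon^{-1}\ll N$, the method reaches tolerance $\epsilon$ after $(2+o(1))\sqrt{N\log\epsilon^{-1}}$ steps. If $\log\epsilon^{-1}\gg\log^3N$, this halting time has universal Gumbel fluctuations. For Gaussian matrices we prove a matching lower bound, with the same constant, for every adaptive algorithm that multiplies vectors by the matrix or its adjoint. The proofs rest on the conditional second moment of the characteristic polynomial and on known results for the spectral radius.
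\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how long the Arnoldi method takes to find an eigenvalue of a large non-Hermitian random matrix. The halting time obeys a limit theorem whose centering, scaling and limit law are common to a whole class of entry distributions. We also show that, for Gaussian matrices, no algorithm based on matrix--vector products is asymptotically faster.

Universality of halting times was discovered experimentally in \cite{PDM,DMOT}. It has since been proved for the Toda algorithm \cite{DT1}, the QR and power methods \cite{DT2}, and the conjugate gradient and MINRES algorithms \cite{PT}. All of these theorems concern Hermitian matrices. In the non-Hermitian case the standard large-scale eigenvalue algorithm is that of Arnoldi \cite{Arn}, and the basic random model is a matrix with iid entries. Three difficulties arise. The eigenvalues fill the unit disk, so none is well separated from the rest. The eigenvectors are not orthogonal. Finally, Ritz values obey no variational principle, and for a general matrix they can behave arbitrarily \cite{DM}.

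The Gaussian case suggests an answer. There the Arnoldi method produces a Hessenberg matrix whose $j$th subdiagonal entry is close to $\sqrt{1-j/N}$ (see \cite{CGT}), and this is roughly the spectral radius of the block not yet explored. One may guess that step $j$ multiplies the error for an eigenvalue $\lambda$ by $\min\{1,\sqrt{1-j/N}/|\lambda|\}$. We prove that the product of these factors gives the error up to a power of $N$, for non-Gaussian entries as well.

\subsection{Relation to previous work and complexity theory}

Kuijlaars \cite{Kui} used potential theory to describe which eigenvalues the Lanczos method finds, and how fast. The unitary case is treated in \cite{HKV}. Theorem~\ref{t:curve} answers the same question for iid matrices. For general matrices, the bounds in \cite{Saad,CEMMU} control the distance from an eigenvector to the Krylov space, which does not by itself give convergence of Ritz pairs. The analysis of GMRES on shifted Gaussian matrices in \cite{CGT} concerns a fixed number of steps, whereas we need between $\sqrt N$ and $N$ steps.

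Lower bounds for adaptive matrix--vector algorithms are known for Hermitian eigenvalue problems \cite{SER,BHSW}, for non-symmetric matrices with a planted outlier \cite{CZ}, and for linear systems \cite{DEM,CEMMU}. These results give the order of the cost on suitable hard instances. Theorem~\ref{t:opt} gives the average-case cost of the non-Hermitian eigenvalue problem with its leading constant, in a range where convergence is superlinear. We know of no earlier determination of even its order of magnitude. The worst-case cost of finding an outermost eigenvalue is a separate question \cite[Problem~3.9]{Simons}.

Our tools have several precedents. The orthogonality of the minors of an iid matrix is exploited in \cite{BCG}. Exposing a random determinant one row at a time is classical, see \cite{NV}. Han and Song \cite{HS} compare a log-determinant with the logarithm of its second moment, for general variance profiles and with error $o(N)$. Finer information on the maximum of the characteristic polynomial in the bulk is in \cite{CL}. We need an error $O(\log N)$, up to the edge and after conditioning on adaptive queries, and we prove this directly.

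\subsection{Open questions}

Our estimates lose a power of $N$. For $\epsilon=N^{-\alpha}$ with $\alpha$ large but fixed, they therefore give the halting time only up to a factor $1+O(\alpha^{-1/2})$, and they do not give its fluctuations. We do not treat discrete entries, restarts or rounding errors. For real non-Gaussian entries Theorem~\ref{t:curve} holds, and parts (1) and (2) of Theorem~\ref{t:univ} would follow from a Gumbel law for the spectral radius.

\section{Main results}

Let $A$ be a real ($\beta=1$) or complex ($\beta=2$) $N\times N$ iid matrix, see Definition~\ref{d:iid}, with eigenvalues $|\lambda_1|\ge\dots\ge|\lambda_N|$. The starting vector $v$ is independent of $A$ and uniform on the unit sphere of $\mathbb R^N$ or $\mathbb C^N$, respectively. An event holds \emph{with high probability} if its probability tends to one as $N\to\infty$. Constants $C$ depend only on the law of the entries. We write $L=\log\epsilon^{-1}$ for a tolerance $0<\epsilon<1$. The fluctuation theorem requires the following.

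\begin{condition}\label{c:eps}
$L/\log^3N\to\infty$ and $\limsup L/N<1/2$.
\end{condition}

Let $\mathcal K_k=\mathrm{span}_{\mathbb C}\{v,Av,\dots,A^{k-1}v\}$. A \emph{Ritz pair} at step $k$ consists of $\theta\in\mathbb C$ and a unit vector $y\in\mathcal K_k$ with $Ay-\theta y\perp\mathcal K_k$. The Arnoldi method computes these pairs and their residuals from $k$ products with $A$. Define
\[
R_k=\min\|Ay-\theta y\|,\qquad R_k(\lambda)=\min\big(\|Ay-\theta y\|+|\theta-\lambda|\big),
\]
where the minima are over all Ritz pairs at steps $1,\dots,k$. For comparison we also consider the power method, with iterates $y_k=A^kv/\|A^kv\|$. The halting times are
\[
\TA=\min\{k:R_k\le\epsilon\},\qquad \TP=\min\{k:\|Ay_k-(y_k^*Ay_k)y_k\|\le\epsilon\}.
\]
For $0\le t\le1$ and $\rho\ge0$ set
\[
I(t,\rho)=\frac12\int_0^t\log^+\frac{\rho^2}{1-s}\,ds,\qquad J(t)=I(t,1)=\frac{t+(1-t)\log(1-t)}2 .
\]
Let $t_\epsilon\in(0,1]$ solve $J(t_\epsilon)=\min\{L/N,1/2\}$. Then $Nt_\epsilon$ is always of order $\min\{N,\sqrt{NL}\}$, and $Nt_\epsilon\sim2\sqrt{NL}$ when $L=o(N)$. Finally, put
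\[
\gamma_N=\log N-2\log\log N-\log2\pi,\qquad \kappa_\epsilon=t_\epsilon/|\log(1-t_\epsilon)|.
\]

\begin{theorem}[Convergence]\label{t:curve}
Let $A$ be a real or complex iid matrix. With high probability, for all $1\le k\le N-1$ and all eigenvalues $\lambda$,
\[
\big|\log R_k(\lambda)+NI(k/N,|\lambda|)\big|\le C\log N,\qquad
\big|\log R_k+NI(k/N,|\lambda_1|)\big|\le C\log N .
\]
\end{theorem}

In particular, exponential convergence to an eigenvalue $\lambda$ inside the unit disk sets in at step $N(1-|\lambda|^2)$.

\begin{theorem}[Universality]\label{t:univ}
Let $A$ be a complex iid matrix or a real Ginibre matrix.
\begin{enumerate}
\item With high probability, $|\TA-Nt_\epsilon|\le C\sqrt{N\log N}$ for all $\epsilon\in(0,1)$.
\item Under Condition~\ref{c:eps}, for $x\in\mathbb R$,
\[
\lim_{N\to\infty}\Prob\left(\frac{Nt_\epsilon-\kappa_\epsilon\sqrt{N\gamma_N}-\TA}{\kappa_\epsilon\sqrt{N/\gamma_N}}\le x\right)=\exp\Big(-\frac\beta2e^{-x}\Big).
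\]
\item If $\beta=2$ and $L/\log N\to\infty$, then for $x>0$,
\[
\lim_{N\to\infty}\Prob\left(\frac{\TP}{2L\sqrt{N\log N}}\le x\right)=e^{-1/x}.
\]
\end{enumerate}
\end{theorem}

A \emph{$k$-query algorithm} evaluates $k$ products, each of the form $Ax$ or $A^*x$, and then outputs a number $\theta\in\mathbb C$. The vectors $x$ are real when $A$ is real. Each query, and the output, may be any measurable function of the earlier answers and of independent randomness.

\begin{theorem}[Optimality]\label{t:opt}
Let $A$ be a real or complex Ginibre matrix and fix $0<\delta<1$. There is a constant $C_\delta$ such that, if $L\ge C_\delta\log N$ and $k\le(1-\delta)Nt_\epsilon$, then
\[
\Prob\big(\dist(\theta,\spec A)\le\epsilon\big)\to0
\]
uniformly over all $k$-query algorithms. If the algorithm also outputs a unit vector $y$, the same holds for $\Prob(\|Ay-\theta y\|\le\epsilon)$.
\end{theorem}

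The next statement shows that our halting criterion controls the true error.

\begin{proposition}\label{p:true}
With high probability, every Ritz pair with residual at most $\epsilon$ satisfies $\dist(\theta,\spec A)\le N^C\epsilon$. If $\beta=2$ and Condition~\ref{c:eps} holds, then with high probability every such pair at step $\TA$ satisfies $|\theta-\lambda_1|\le N^C\epsilon$.
\end{proposition}

Together, these results show that for $L/\log N\to\infty$ the matrix--vector complexity of computing one eigenvalue of a Ginibre matrix is $(1+o(1))Nt_\epsilon$. The Arnoldi method attains it without using $A^*$.

Section~\ref{s:rmt} collects and proves the random matrix estimates. Section~\ref{s:alg} describes the algorithms, and Section~\ref{s:proofs} contains the proofs of the three theorems. Proposition~\ref{p:true} is proved in Appendix~\ref{a:err}, and two lemmas on quadratic forms are proved in Appendix~\ref{a:neg}.

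\section{Results from random matrix theory}\label{s:rmt}

\begin{definition}[iid matrix]\label{d:iid}
Let $\xi$ be a random variable, with law independent of $N$, such that $\E\xi=0$, $\E|\xi|^2=1$ and all moments are finite. For $\beta=1$, $\xi$ is real with a bounded density on $\mathbb R$. For $\beta=2$, $\xi$ has a bounded density on $\mathbb C$ and $\E\xi^2=0$. An iid matrix has independent entries distributed as $\xi/\sqrt N$. It is a Ginibre matrix if $\xi$ is Gaussian.
\end{definition}

We use the following results on the edge of the spectrum. The complex case is due to Cipolloni, Erd\H os and Xu \cite{CEX}, following Rider \cite{Rid} for Gaussian entries. The real case is due to Rider and Sinclair \cite{RS}.

\begin{theorem}\label{t:edge}
Let $G_j=\sqrt{4N\gamma_N}\,(|\lambda_j|-1)-\gamma_N$. For a complex iid matrix or a real Ginibre matrix, $\Prob(G_1\le x)\to\exp(-\frac\beta2e^{-x})$. In the complex case, $(G_1,G_2)$ converges in distribution to the two largest points of a Poisson process with intensity $e^{-x}dx$.
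\end{theorem}

The difference of those two points is a standard exponential variable. For both classes of matrices the theorem implies that, with high probability,
\begin{equation}\label{e:rho}
1\le|\lambda_1|\le1+\sqrt{N^{-1}\log N}.
\end{equation}

We write $a\preceq b$ if $a\le N^Cb$, and $a\simeq b$ if $a\preceq b\preceq a$. Let $\chi(z)=\det(z-A)$, and let
\[
\phi(z)=\begin{cases}(|z|^2-1)/2,&|z|\le1,\\ \log|z|,&|z|\ge1,\end{cases}
\]
be the logarithmic potential of the circular law. It is $1$-Lipschitz. Elementary calculus shows that, for $0\le t\le 1$,
\begin{equation}\label{e:I}
\phi(\rho)-(1-t)\log\rho+J(t)\ \begin{cases}=I(t,\rho),&\rho\ge\rho_t:=\sqrt{1-t},\\ \ge0=I(t,\rho),&\rho\le\rho_t.\end{cases}
\end{equation}
Thus $I$ is nondecreasing and $1$-Lipschitz in $\rho$, and $I(t,\rho)=t\log\rho+J(t)$ for $\rho\ge1$. We also note that $J'(t)=\frac12|\log(1-t)|\ge t/2$, $J''\ge1/2$ and $t^2/4\le J(t)\le t^2/2$.

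\subsection{Moments of determinants}

Let $M$ be any deterministic complex $N\times N$ matrix. Let $X$ vanish outside a block with row set $\mathsf R$ and column set $\mathsf C$, and have independent entries distributed as $\xi/\sqrt N$ inside the block. Expand
\[
\det(M+X)=\sum_{\sigma\subset\mathsf R,\ \tau\subset\mathsf C,\ |\sigma|=|\tau|}D_{\sigma,\tau}\det X_{\sigma,\tau},
\]
where $D_{\sigma,\tau}$ is a signed complementary minor of $M$. Distinct multilinear monomials in the entries of $X$ are orthogonal. Hence so are the minors of $X$, and a minor of order $r$ has second moment $r!N^{-r}$. Define
\[
u_r=\frac{r!}{N^r}\sum_{|\sigma|=|\tau|=r}|D_{\sigma,\tau}|^2,\qquad U_s=\sum_{r\ge s}u_r,
\]
so that $U_0=\E|\det(M+X)|^2$.

When $X=A$ and $M=-z$, we denote $u_r$ and $U_s$ by $w_r(z)$ and $W_s(z)$. Only principal minors contribute, so
\[
w_r(z)=\frac{N!}{N^N}\,\frac{(N|z|^2)^{N-r}}{(N-r)!}.
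\]
If $|z|^2\ge1-s/N$, the largest term of $W_s$ is $w_s$. Otherwise $W_s$ contains the largest term of the series $N!N^{-N}e^{N|z|^2}$. Stirling's formula and \eqref{e:I} give, uniformly in $z$ and $0\le s\le N$,
\begin{equation}\label{e:W}
W_s(z)\simeq\exp\big(2N\phi(z)-2NI(s/N,|z|)\big).
\end{equation}

To \emph{expose} a column $c\in\mathsf C$ is to add that column of $X$ to $M$ and remove $c$ from $\mathsf C$. We write its entries as $x=\bxi/\sqrt N\in\mathbb C^{\mathsf R}$, and denote the new value of $U_s$ by $U_s'$.

\begin{lemma}\label{l:column}
Fix $s\ge0$. There are a deterministic vector $a_c$ and matrix $B_c$ such that $U_s'=\|a_c+B_c\bxi\|^2$. Moreover:
\begin{enumerate}
\item $\E U_s'\ge U_s-u_s$, and $\E U_0'=U_0$;
\item $\|B_c\|_{\mathrm F}^2\ge(s+1)\|B_c\|^2$;
\item $\sum_{c\in\mathsf C}\|B_c\|^2\le U_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau\not\ni c$ have size $r$, and regard $\omega_\tau=(D_{\sigma,\tau\cup c})_{|\sigma|=r+1}$ as an element of the exterior power $\Lambda^{r+1}\mathbb C^{\mathsf R}$. By Laplace expansion along column $c$, the new coefficients are
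\[
(D'_{\sigma,\tau})_\sigma=(D_{\sigma,\tau})_\sigma\pm\iota_x\omega_\tau,
\]
where $\iota_x$ is the interior product and the sign depends only on $\tau$ and $c$. Stack these vectors over all $\tau$ with $r\ge s$, with weights $(r!N^{-r})^{1/2}$. This defines $a_c$ and $B_c$.

The interior product satisfies $\|\iota_x\omega\|\le\|x\|\,\|\omega\|$ and $\sum_i\|\iota_{e_i}\omega\|^2=(r+1)\|\omega\|^2$ on $\Lambda^{r+1}$. Let $u_r^c$ be the part of $u_r$ that comes from column sets containing $c$. Then
\[
\|a_c\|^2=\sum_{r\ge s}(u_r-u_r^c),\qquad
\|B_c\|_{\mathrm F}^2=\sum_{r\ge s}u^c_{r+1},\qquad
\|B_c\|^2\le\sum_{r\ge s}\frac{u^c_{r+1}}{r+1}.
\]
This gives (2). It also gives $\E U_s'=U_s-u_s^c$, and (1) follows because $u_s^c\le u_s$ and $u_0^c=0$. Finally, (3) follows from $\sum_cu_r^c=ru_r$.
\end{proof}

From now on $q=3\beta/8$.

\begin{proposition}\label{p:neg}
If $U_0>0$, then $\E|\det(M+X)|^{-2q}\preceq U_0^{-q}$, uniformly in $M$, $\mathsf R$ and $\mathsf C$.
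\end{proposition}

\begin{proof}
Let $n=|\mathsf C|\ge1$. By Lemma~\ref{l:column}(3) with $s=0$, some column has $\|B_c\|^2\le U_0/n$. Expose it. Since $\E U_0'=U_0$, Lemma~\ref{l:B1} applied to $U_0'/U_0$ gives
\[
\E(U_0')^{-q}\le(1+C/n)\,U_0^{-q}.
\]
Repeat, choosing each column as a function of those already exposed. When none is left, $U_0$ equals $|\det(M+X)|^2$. The accumulated factor is at most $\prod_{n\le N}(1+C/n)\preceq1$.
\end{proof}

\subsection{A condition that holds with high probability}

\begin{condition}\label{c:good}
For a fixed constant $K\geq 1$:
\begin{enumerate}
\item $\|A\|\le3$;
\item $|\chi(z)|+|\chi'(z)|+\|\adj(z-A)\|\le N^Ke^{N\phi(z)}$ for $|z|\le5$;
\item $|\lambda_i-\lambda_j|\ge N^{-K}$ for $i\ne j$, and $|\chi'(\lambda_j)|\ge N^{-K}e^{N\phi(\lambda_j)}$ for all $j$;
\item $|l_j^*v|\ge N^{-K}$ for all $j$, where $l_j$ is a unit left eigenvector for $\lambda_j$.
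\end{enumerate}
\end{condition}

\begin{theorem}\label{t:good}
For every iid ensemble there is a $K$ such that Condition~\ref{c:good} holds with high probability.
\end{theorem}

\begin{proof}
Item (1) follows from $\|A\|\to2$, see \cite[Theorem~5.8]{BS}. For a fixed unit vector $l$ we have $\Prob(|l^*v|\le x)\le C\sqrt Nx$. Conditioning on $A$ and taking $x=N^{-2}$ gives (4).

The determinant $\chi(z)$ is affine in the entry $A_{ij}$, with coefficient $-\adj(z-A)_{ji}$. Hence $\E|\adj(z-A)_{ji}|^2\le N\,\E|\chi(z)|^2=NW_0(z)$. By \eqref{e:W}, Proposition~\ref{p:neg} and Markov's inequality, with high probability
\begin{equation}\label{e:int}
\int_{|z|\le6}\Big[\big(|\chi(z)|^2+\|\adj(z-A)\|_{\mathrm F}^2\big)e^{-2N\phi(z)}+\big|\chi(z)e^{-N\phi(z)}\big|^{-2q}\Big]d^2z\preceq1 .
\end{equation}
On a disk of radius $1/N$ the function $N\phi$ varies by at most $2$. Cauchy estimates on such disks give (2), and also $|\chi''(z)|\preceq e^{N\phi(z)}$ for $|z|\le5$.

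We turn to the gaps in (3). For $\beta=1$, the minimum gap theorem of \cite{BGKS} states that a matrix with independent real entries of bounded density has, in our setting, all gaps at least $N^{-C}$ with high probability. For $\beta=2$, suppose that $|\lambda_i-\lambda_j|\le g$ with $i\ne j$ and $0<g\le1/N$. The bound on $\chi''$ gives $|\chi(z)|e^{-N\phi(z)}\preceq g^2$ for $|z-\lambda_i|\le g$. Then \eqref{e:int} forces $g^{2-4q}=g^{-1}\preceq1$.

In both cases, then, all gaps are at least some $g$ with $1\preceq g\le1$. For $|z-\lambda_j|\le g/N$,
\[
|\chi(z)|\le\prod_{i\ne j}|z-\lambda_i|\le(1+1/N)^{N}|\chi'(\lambda_j)|.
\]
Inserting this in \eqref{e:int} gives $(g/N)^2\,|\chi'(\lambda_j)e^{-N\phi(\lambda_j)}|^{-2q}\preceq1$, which completes (3).
\end{proof}

\section{Fundamentals of the algorithms}\label{s:alg}

\subsection{The Arnoldi and power methods}

For a polynomial $P$ write $\|P\|_v=\|P(A)v\|$. Under Condition~\ref{c:good} the vector $v$ is cyclic, so this is a Hilbert norm on the polynomials of degree less than $N$. Let $p_0,\dots,p_{N-1}$ be orthonormal for it, with $\deg p_i=i$. The vectors $p_i(A)v$ form the Arnoldi basis.

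If $\theta$ is a zero of $p_i$ and $Q(z)=p_i(z)/(z-\theta)$, then $y=Q(A)v/\|Q\|_v$ lies in $\mathcal K_i$, and
\begin{equation}\label{e:ritz}
Ay-\theta y=\frac{p_i(A)v}{\|Q\|_v}\perp\mathcal K_i .
\end{equation}
So $(\theta,y)$ is a Ritz pair at step $i$ with residual $1/\|Q\|_v$. Our analysis goes through the extremal quantity
\begin{equation}\label{e:Lam}
\Lambda_k(\lambda)=\max\{|P'(\lambda)|:\deg P\le k,\ \|P\|_v\le1\}=\Big(\sum_{i\le k}|p_i'(\lambda)|^2\Big)^{1/2}.
\end{equation}
For the power method, the Rayleigh quotient minimizes the residual, so
\begin{equation}\label{e:pow}
\|Ay_k-(y_k^*Ay_k)y_k\|=\min_{\theta\in\mathbb C}\frac{\|z^k(z-\theta)\|_v}{\|z^k\|_v}.
\end{equation}

\subsection{General matrix--vector algorithms}\label{s:gen}

Let $A$ be a Ginibre matrix and consider a $k$-query algorithm with $k<N$. We may assume that each query is a unit vector orthogonal to the earlier queries on the same side. After $j$ queries, let $\mathcal V$ and $\mathcal W$ be the spans of the vectors to which $A$ and $A^*$ have been applied, so that $\dim\mathcal V+\dim\mathcal W=j$. Let $\mathcal F_j$ be generated by the answers and by the algorithm's randomness. With $\Pi$ denoting orthogonal projections, write
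\[
A=A_j+X,\qquad X=\Pi_{\mathcal W^\perp}A\,\Pi_{\mathcal V^\perp}.
\]
The matrix $A_j$ is $\mathcal F_j$-measurable. Given $\mathcal F_j$, the matrix of $X$ in orthonormal bases of $\mathcal V^\perp$ and $\mathcal W^\perp$ has independent Gaussian entries distributed as $\xi/\sqrt N$. This standard fact (compare \cite{SER}) follows by induction. Indeed, by rotation invariance the next query may be taken to be a basis vector, and then it reveals exactly one column or one row of $X$.

We are therefore in the setting of Lemma~\ref{l:column}, or of its transpose, with $M=A_j-z$. Denote the corresponding quantities by $u_r^{(j)}(z)$ and $U_s^{(j)}(z)$. They do not depend on the choice of bases, as \eqref{e:Y} below shows. In particular,
\[
U_0^{(j)}(z)=\E\big[|\chi(z)|^2\,\big|\,\mathcal F_j\big],\qquad U_s^{(0)}=W_s .
\]

\section{Proofs of the main theorems}\label{s:proofs}

As in \cite{DT2}, we first estimate the errors deterministically, under a condition on the matrix, and bring in the edge statistics afterwards.

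\subsection{Technical lemmas}

\begin{lemma}\label{l:norm}
Given Condition~\ref{c:good}, $\|P\|_v\simeq\max_j|P(\lambda_j)|$ for every polynomial $P$. Also, $\dist(\theta,\spec A)\preceq\|Ay-\theta y\|$ for every $\theta$ and every unit vector $y$.
\end{lemma}

\begin{proof}
The spectral projections $E_j=\adj(\lambda_j-A)/\chi'(\lambda_j)$ have norm at most $N^{2K}$. The upper bound on $\|P\|_v$ follows from $P(A)=\sum_jP(\lambda_j)E_j$. The second claim follows from $(A-\theta)^{-1}=\sum_j(\lambda_j-\theta)^{-1}E_j$. Finally, $\|P\|_v\ge|l_j^*P(A)v|\ge N^{-K}|P(\lambda_j)|$.
\end{proof}

\begin{lemma}\label{l:ext}
Given Condition~\ref{c:good}, $\Lambda_k(\lambda)\simeq e^{NI(k/N,|\lambda|)}$ for all $1\le k\le N-1$ and all eigenvalues $\lambda$.
\end{lemma}

\begin{proof}
Put $t=k/N$ and $n=N-k$.

\emph{Upper bound.} Let $\deg P\le k$ and $\|P\|_v\le1$, so that $|P(\lambda_j)|\preceq1$. Since $z^{n-1}P(z)$ has degree less than $N$, Lagrange interpolation gives
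\[
z^{n-1}P(z)=\sum_j\frac{\lambda_j^{n-1}P(\lambda_j)}{\chi'(\lambda_j)}\,\frac{\chi(z)}{z-\lambda_j}.
\]
By \eqref{e:I} at $t+1/N$,
\[
|\lambda_j|^{n-1}e^{-N\phi(\lambda_j)}\le e^{NJ(t+1/N)}\le\sqrt{eN}\,e^{NJ(t)}.
\]
Also $|\chi(z)/(z-\lambda_j)|\preceq e^{N\phi(z)}$ for $|z|\le4$. This follows from the bound on $\chi$ if $|z-\lambda_j|\ge1/N$, and from the bound on $\chi'$ otherwise. On the circle $|z|=r:=\max\{|\lambda|,\rho_t\}+1/N$ we obtain
\[
|P(z)|\preceq r^{-n}e^{N\phi(r)+NJ(t)}=e^{NI(t,r)}\le e^{1+NI(t,|\lambda|)}.
\]
The circle is at distance at least $1/N$ from $\lambda$, so Cauchy's estimate bounds $P'(\lambda)$ as claimed.

\emph{Lower bound.} The polynomial $P(z)=z$ shows that $\Lambda_k\ge1/3$. We may therefore assume that $e^{NI(t,|\lambda|)}\ge2N^{2K+2}$, which implies $|\lambda|>\rho_t+1/N$. Split the characteristic polynomial as
\[
\chi(z)=\sum_ma_mz^m=z^nP(z)+Q(z),\qquad\deg P=k,\quad\deg Q<n.
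\]
Cauchy's estimate on $|z|=\rho_t$ and \eqref{e:I} give
\[
|a_m|\rho_t^{m-n}\le N^Ke^{N\phi(\rho_t)}\rho_t^{-n}=N^Ke^{-NJ(t)}=:S.
\]
Hence $|P(z)|\le NS$ for $|z|\le\rho_t$, and $|z^{-n}Q(z)|\le NS$ for $|z|\ge\rho_t$. At a nonzero eigenvalue $P=-z^{-n}Q$. So $|P(\lambda_j)|\le NS$ for every $j$, and $\|P\|_v\preceq S$.

On the other hand, $P'(\lambda)=\lambda^{-n}\chi'(\lambda)-(z^{-n}Q)'(\lambda)$. The last term is at most $N^2S$ in modulus, by Cauchy's estimate on the disk of radius $1/N$ about $\lambda$. Condition~\ref{c:good}(3) and \eqref{e:I} then give
\[
|P'(\lambda)|\ge N^{-2K}Se^{NI(t,|\lambda|)}-N^2S\ge\tfrac12N^{-2K}Se^{NI(t,|\lambda|)}.\qedhere
\]
\end{proof}

\subsection{Main estimates for the Arnoldi method}

\begin{lemma}\label{l:ritz}
Given Condition~\ref{c:good}, $R_k(\lambda)\simeq1/\Lambda_k(\lambda)$ for all $1\le k\le N-1$ and all eigenvalues $\lambda$.
\end{lemma}

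\begin{proof}
By \eqref{e:Lam}, some $1\le i\le k$ has $|p_i'(\lambda)|\ge\Lambda_k(\lambda)/\sqrt N$. The derivative $p_i'$ is the sum of the $i$ polynomials $p_i(z)/(z-\theta)$, where $\theta$ runs over the zeros of $p_i$ with multiplicity. One of them, say $Q$, has $|Q(\lambda)|\ge N^{-3/2}\Lambda_k(\lambda)$. By \eqref{e:ritz} and Lemma~\ref{l:norm}, the corresponding Ritz pair satisfies
\[
\|Ay-\theta y\|=\frac1{\|Q\|_v}\preceq\frac1{|Q(\lambda)|},\qquad
|\theta-\lambda|=\frac{|p_i(\lambda)|}{|Q(\lambda)|}\preceq\frac1{|Q(\lambda)|}.
\]
This proves the upper bound.

Conversely, take any $\theta$ and any unit vector $y=Q(A)v$ with $\deg Q<k$. Put $\eta=\|Ay-\theta y\|+|\theta-\lambda|$. The polynomial $P=(z-\lambda)Q$ has $\|P\|_v\le\eta$, so
\[
|Q(\lambda)|=|P'(\lambda)|\le\eta\Lambda_k(\lambda),\qquad
|Q(\lambda_j)|=\frac{|P(\lambda_j)|}{|\lambda_j-\lambda|}\preceq\eta\quad(\lambda_j\ne\lambda).
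\]
Since $\Lambda_k\ge1/3$, Lemma~\ref{l:norm} gives $1=\|Q\|_v\preceq\eta\Lambda_k(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:curve}]
The first estimate follows from Theorem~\ref{t:good} and Lemmas~\ref{l:ext} and~\ref{l:ritz}. For the second, note that $R_k\le R_k(\lambda_1)$. By Lemma~\ref{l:norm}, the pair that attains $R_k$ shows that $R_k(\lambda)\preceq R_k$ for some eigenvalue $\lambda$. Now use $I(k/N,|\lambda|)\le I(k/N,|\lambda_1|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:univ}(1) and (2)]
Work on the event where \eqref{e:rho} and the conclusion of Theorem~\ref{t:curve} hold. Write $t=t_\epsilon$ and $T=\TA$, and set
\[
F(k)=k\log|\lambda_1|+NJ(k/N).
\]
Then $|\log R_k+F(k)|\le C\log N$ for $1\le k\le N-1$. Let $D=C_1\sqrt{N\log N}$, with $C_1\ge2$ and $C_1^2>4C$.

If $k=\lceil Nt+D\rceil\le N-1$, then $NJ(t)=L$, and $J''\ge1/2$ gives $F(k)\ge L+D^2/4N$. Hence $T\le k$. If $k\ge N$, the same conclusion holds because $T\le N$. Next, if $k=\lfloor Nt-D\rfloor\ge1$, then
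\[
L\ge NJ(t)\ge NJ(k/N)+\frac{kD}{2N}+\frac{D^2}{4N}\ge F(k)+\frac{D^2}{4N},
\]
where the last step uses \eqref{e:rho}. Hence $T>k$. This proves (1).

Now assume Condition~\ref{c:eps}. Then $t$ is bounded away from $1$ and is of order $\sqrt{L/N}$, and $1<T<N$ by (1). We have $R_T\le\epsilon<R_{T-1}$ and $F(T)-F(T-1)=O(1)$. Therefore
\begin{equation}\label{e:FT}
F(T)=L+O(\log N).
\end{equation}
Put $d=Nt-T$, which is $O(\sqrt{N\log N})$. Taylor expansion and \eqref{e:rho} give
\[
F(T)=L+Nt(|\lambda_1|-1)-dJ'(t)+O(\log N).
\]
Since $t/J'(t)=2\kappa_\epsilon$, it follows that $d=2\kappa_\epsilon N(|\lambda_1|-1)+O(t^{-1}\log N)$. Equivalently,
\[
\frac{d-\kappa_\epsilon\sqrt{N\gamma_N}}{\kappa_\epsilon\sqrt{N/\gamma_N}}=G_1+O\Big(\sqrt{L^{-1}\log^3N}\Big).
\]
The error tends to zero, and Theorem~\ref{t:edge} gives (2).
\end{proof}

\subsection{Main estimates for the power method}

Here the halting time is governed by the two outermost eigenvalues, as it is in the Hermitian case \cite{DT2}.

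\begin{proof}[Proof of Theorem~\ref{t:univ}(3)]
Assume Condition~\ref{c:good}. By \eqref{e:pow} and Lemma~\ref{l:norm}, the residual at step $k$ is
\[
\simeq\min_\theta\max_j|\lambda_j/\lambda_1|^k|\lambda_j-\theta|\simeq|\lambda_2/\lambda_1|^k,
\]
uniformly in $k$. For the upper bound take $\theta=\lambda_1$. For the lower bound, note that every $\theta$ is at distance at least $N^{-K}/2$ from $\lambda_1$ or from $\lambda_2$. By Theorem~\ref{t:edge}, $2\sqrt{N\log N}\,\log|\lambda_1/\lambda_2|$ converges in distribution to a standard exponential variable $\mathcal E$. So with high probability
\[
\TP\log|\lambda_1/\lambda_2|=L+O(\log N),
\]
and the rescaled halting time converges in distribution to $1/\mathcal E$.
\end{proof}

\subsection{Main estimates for general algorithms}

We use the notation of Section~\ref{s:gen}. The idea is that an algorithm which has located an eigenvalue near $z$ has made $U_0^{(k)}(z)$ small. We bound the speed at which this can happen. For this we follow $U_s^{(j)}$ with $s$ large, since by Lemma~\ref{l:column}(2) it hardly fluctuates.

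\begin{lemma}\label{l:drift}
Let $z\ne0$ and $s+j\le N-1$. For every algorithm,
\[
\E\big[U_s^{(j+1)}(z)\,\big|\,\mathcal F_j\big]\ge\frac{W_{s+j+1}(z)}{W_{s+j}(z)}\,U_s^{(j)}(z).
\]
\end{lemma}

\begin{proof}
We omit the superscript $(j)$. We claim that for $r+j\le N-1$,
\begin{equation}\label{e:ratio}
u_{r+1}\ge\frac{N-j-r}{N|z|^2}\,u_r=\frac{w_{r+j+1}}{w_{r+j}}\,u_r .
\end{equation}
By continuity in $z$ we may assume that $M=A_j-z$ is invertible. In the real case we complexify $\mathcal V$ and $\mathcal W$. Let $Y=\Pi_{\mathcal V^\perp}M^{-1}$, regarded as a map from $\mathcal W^\perp$ to $\mathcal V^\perp$, and let $s_i$ be its singular values. Since $\det(M+X)=\det M\,\det(1+YX)$, the Cauchy--Binet formula gives
\begin{equation}\label{e:Y}
u_r=\frac{r!}{N^r}\,|\det M|^2\,e_r,\qquad e_r=\sum_{|\sigma|=r}\prod_{i\in\sigma}s_i^2 .
\end{equation}

The vectors $x\in\mathcal V^\perp$ with $Mx\in\mathcal W^\perp$ form a space of dimension at least $N-j$. For such $x$ we have $Mx=-z\Pi_{\mathcal W^\perp}x$, because $\Pi_{\mathcal W^\perp}A_j\Pi_{\mathcal V^\perp}=0$. Thus $\|Y(Mx)\|=\|x\|\ge\|Mx\|/|z|$, and at least $N-j$ of the $s_i$ are at least $1/|z|$. Consequently
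\[
(r+1)e_{r+1}=\sum_{|\sigma|=r}\Big(\prod_{i\in\sigma}s_i^2\Big)\sum_{i\notin\sigma}s_i^2\ge\frac{N-j-r}{|z|^2}\,e_r,
\]
which is \eqref{e:ratio}.

Iterating \eqref{e:ratio} and summing over $s\le r\le N-j$ gives $U_s\ge u_sW_{s+j}/w_{s+j}$. Hence $U_s-u_s\ge U_sW_{s+j+1}/W_{s+j}$, and Lemma~\ref{l:column}(1) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:opt}]
Increasing $\epsilon$ if necessary, we may assume that $L\le N/2$. Then $t=t_\epsilon$ satisfies $NJ(t)=L$ and $\sqrt{2NL}\le Nt\le2\sqrt{NL}$. After adding queries we may also assume that $k=\lfloor(1-\delta)Nt\rfloor$. Set
\[
s=\lfloor\delta Nt/2\rfloor,\qquad m=\lceil4/\delta\rceil .
\]
For large $N$ we have $s\ge4m$, $k/s\le4/\delta$ and $s+k\le(1-\delta/2)Nt$.

Fix $z\ne0$ and put $Z_j(z)=U_s^{(j)}(z)/W_{s+j}(z)$, so that $Z_0=1$. Lemma~\ref{l:drift} says that $\E[Z_{j+1}\mid\mathcal F_j]\ge Z_j$. By Lemmas~\ref{l:column}(2) and~\ref{l:B2},
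\[
\E[Z_{j+1}^{-m}\mid\mathcal F_j]\le(1-2m/s)^{-m}Z_j^{-m}.
\]
Therefore $\E Z_k(z)^{-m}\le e^{4m^2k/s}\le e^{16m^2/\delta}$. By Markov's inequality, the event
\[
\Omega=\Big\{\int_{|z|\le3}Z_k(z)^{-m}\,d^2z\le N\Big\}\in\mathcal F_k
\]
has probability $1-O_\delta(1/N)$.

Let $\mathcal S$ be the event that Condition~\ref{c:good} and \eqref{e:rho} hold and that $\dist(\theta,\spec A)\le\epsilon$. It suffices to show that $\Prob(\mathcal S\mid\mathcal F_k)\to0$ uniformly on $\Omega$. Fix a realization of $\mathcal F_k$ in $\Omega$, and with it the output $\theta$. We may assume that the disk $|z-\theta|\le\epsilon$ lies in $|z|\le\rho_+:=1+2\sqrt{N^{-1}\log N}$, for otherwise $\mathcal S$ cannot occur.

By the definition of $\Omega$, this disk contains a point $z\ne0$ with $Z_k(z)\ge(\epsilon^2/N)^{1/m}$. Since $J$ is convex and $J(0)=0$,
\[
NI\Big(\frac{s+k}N,|z|\Big)\le NJ\big((1-\delta/2)t\big)+Nt\log\rho_+\le(1-\delta/2)L+4\sqrt{L\log N}.
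\]
Using $U_0^{(k)}\ge Z_kW_{s+k}$ and \eqref{e:W}, we get
\[
U_0^{(k)}(z)\succeq\exp\Big(2N\phi(z)-\frac{2L}m-(2-\delta)L-8\sqrt{L\log N}\Big).
\]
On $\mathcal S$ there is an eigenvalue within $2\epsilon\le1/N$ of $z$, and the bound on $\chi'$ gives $|\chi(z)|^2\preceq e^{2N\phi(z)-2L}$. So on $\mathcal S$,
\[
|\chi(z)|^2/U_0^{(k)}(z)\preceq\exp\big(-\delta L/2+8\sqrt{L\log N}\big).
\]
Now apply Proposition~\ref{p:neg} conditionally on $\mathcal F_k$, followed by Markov's inequality:
\[
\Prob(\mathcal S\mid\mathcal F_k)\le N^C\exp\big(-q\delta L/2+8q\sqrt{L\log N}\big).
\]
This is at most $1/N$ when $L\ge C_\delta\log N$ and $C_\delta$ is large enough.

For the second assertion, Lemma~\ref{l:norm} shows that under Condition~\ref{c:good} a residual at most $\epsilon$ implies $\dist(\theta,\spec A)\le\epsilon':=N^C\epsilon$. The function $L\mapsto t_\epsilon$ is concave and vanishes at $L=0$. Hence $t_{\epsilon'}\ge(1-CL^{-1}\log N)t_\epsilon\ge(1-\delta/2)t_\epsilon$ for large $C_\delta$. Apply the first assertion with $\epsilon'$ and $\delta/2$.
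\end{proof}

\appendix

\section{Error analysis}\label{a:err}

\begin{proof}[Proof of Proposition~\ref{p:true}]
The first assertion follows from Theorem~\ref{t:good} and Lemma~\ref{l:norm}. For the second, let $T=\TA$ and suppose that a pair with residual at most $\epsilon$ at step $T$ has $|\theta-\lambda_j|\preceq\epsilon$ for some $j\ge2$. Then $R_T(\lambda_j)\preceq\epsilon$, and Theorem~\ref{t:curve} gives
\[
NI(T/N,|\lambda_2|)\ge L-O(\log N).
\]
With high probability $|\lambda_2|\ge1$, and comparison with \eqref{e:FT} yields $T\log|\lambda_1/\lambda_2|=O(\log N)$. But $T$ is of order $\sqrt{NL}$, and $2\sqrt{N\log N}\log|\lambda_1/\lambda_2|$ has an exponential limit law. Since $\sqrt{L/\log N}\gg\log N$, this event has probability $o(1)$.
\end{proof}

\section{Negative moments of quadratic forms}\label{a:neg}

Throughout, $Z=\|a+B\bxi\|^2$. Here $a$ and $B$ are a complex vector and matrix of any dimensions, and $\bxi$ has independent entries distributed as $\xi$. Thus $\E Z=\|a\|^2+\|B\|_{\mathrm F}^2$.

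\begin{lemma}\label{l:B1}
If $\E Z=1$, then $\E Z^{-q}\le1+C\|B\|^2$, where $q=3\beta/8$.
\end{lemma}

\begin{proof}
We first show that $\E Z^{-7q/6}\le C$. The variable $Z$ is a convex combination of variables $|Y|^2$, where $Y=\alpha+\sum_jb_j\xi_j$ and $|\alpha|^2+\|b\|^2=1$. By convexity it suffices to bound $\E|Y|^{-7\beta/8}$, and we may assume $b\ne0$.

We use the inequality of Bobkov and Chistyakov \cite{BC}. If independent random vectors in $\mathbb R^d$ have densities bounded by $M_j$, then their sum has a density bounded by $(e^{-1}\sum_jM_j^{-2/d})^{-d/2}$. Apply it with $d=2$ if $\beta=2$. If $\beta=1$, apply it with $d=1$ to whichever of the real and imaginary parts of $b$ has the larger norm. In both cases
\[
\Prob(|Y|\le x)\le C(x/\|b\|)^\beta .
\]
For $x\le1/4$ we also have $\Prob(|Y|\le x)\le C\|b\|^{8\beta}$. This is trivial if $\|b\|\ge1/2$. Otherwise the event forces $|\sum_jb_j\xi_j|\ge1/2$, and Markov's inequality applies. The geometric mean of the two bounds, with weights $8/9$ and $1/9$, is $Cx^{8\beta/9}$. Since $8/9>7/8$, the claim follows.

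Next, $Z-1=2\,\mathrm{Re}\,(a^*B\bxi)+(\|B\bxi\|^2-\|B\|_{\mathrm F}^2)$. The moment inequalities for linear and quadratic forms \cite[Lemma~B.26]{BS} give, for $p\ge2$,
\[
(\E|Z-1|^p)^{1/p}\le C_p\big(\|B^*a\|+\|B^*B\|_{\mathrm F}\big)\le2C_p\|B\|.
\]
In particular $\E(Z-1)^2\le C\|B\|^2$ and $\Prob(Z<1/2)\le C\|B\|^{14}$. By Taylor's formula,
\[
Z^{-q}\le1-q(Z-1)+C(Z-1)^2+Z^{-q}\mathbf 1_{\{Z<1/2\}}.
\]
By H\"older's inequality, the last term has expectation at most
\[
(\E Z^{-7q/6})^{6/7}\,\Prob(Z<1/2)^{1/7}\le C\|B\|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:B2}
Let $\xi$ be Gaussian, and let $s$ and $m$ be positive integers with $s>2m$. If $\E Z>0$ and $\|B\|_{\mathrm F}^2\ge s\|B\|^2$, then $\E Z^{-m}\le(1-2m/s)^{-m}(\E Z)^{-m}$.
\end{lemma}

\begin{proof}
We may assume $B\ne0$. Put $\mu=\|B\|_{\mathrm F}^2/s$. Diagonalizing $Z$ as a real quadratic form gives
\[
Z=\alpha_0^2+\sum_{i\ge1}(\alpha_i+\sqrt{\mu_i}\,g_i)^2,
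\]
with independent real standard Gaussians $g_i$. Here $\sum_{i\ge0}\alpha_i^2=\|a\|^2$, $\sum_i\mu_i=s\mu$ and $0\le\mu_i\le\mu$. For $x>0$, concavity of the logarithm and the inequality $y\ge\log(1+y)$ give
\begin{align*}
-\log\E e^{-xZ}&=x\alpha_0^2+\sum_{i\ge1}\Big[\frac12\log(1+2x\mu_i)+\frac{x\alpha_i^2}{1+2x\mu_i}\Big]\\
&\ge\frac s2\log(1+2x\mu)+\frac{x\|a\|^2}{1+2x\mu}\ \ge\ \frac s2\log\Big(1+\frac{2x\,\E Z}s\Big).
\end{align*}
So the Laplace transform of $Z/\E Z$ is at most that of $V/s$, where $V$ is a chi-squared variable with $s$ degrees of freedom. Since $Z^{-m}=\Gamma(m)^{-1}\int_0^\infty x^{m-1}e^{-xZ}dx$, we conclude that
\[
\E(Z/\E Z)^{-m}\le\E(V/s)^{-m}=\prod_{i=1}^m\frac s{s-2i}\le(1-2m/s)^{-m}.\qedhere
\]
\end{proof}

\end{document}
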